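# Inertial waves in a rotating spherical shell at vanishing viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the linearized Navier–Stokes equations in a rotating spherical shell, with no-slip or stress-free walls, as the viscosity ν tends to zero. For every aspect ratio and every azimuthal wave number we prove the following on an open dense set of frequencies. The dissipation rate of a forced wave has a limit, which is generically positive and does not depend on the damping mechanism. The viscous resolvent has norm of exact order $\nu^{-1/3}$. Each such frequency has a fixed complex neighbourhood free of viscous eigenvalues. This confirms predictions of Ogilvie–Lin and of Rieutord–Georgeot–Valdettaro. The first two results also hold at the attractor frequencies of smooth axisymmetric containers and of smooth planar aquaria.

## 1. Introduction

### 1.1. The problem

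Let $\Omega\subset\mathbb R^3$ be a bounded connected open set with smooth boundary, invariant under the rotations $R_\vartheta$ about $e_3$. Small forced motions of a rotating fluid in Ω obey
$$\partial_tu+e_3\times u+\nabla p=\nu\Delta u+fe^{-i\omega t},\qquad \operatorname{div}u=0. \tag{1}$$

Fix $m\in\mathbb Z$. Let $H$ be the space of $u\in L^2(\Omega;\mathbb C^3)$ that are orthogonal to all gradients and satisfy $u(R_\vartheta x)=e^{im\vartheta}R_\vartheta u(x)$. Let $\mathbb P$ be the Leray projection. The *Poincaré operator* $Pu=-i\mathbb P(e_3\times u)$ is self-adjoint on $H$, and $\|P\|\le1$.

Let $Q$ be the Stokes operator, defined by the form $q(u)=\frac12\int|\nabla u+\nabla u^T|^2$ on
$$V=H\cap H^1_0\ \text{ (no-slip)}\qquad\text{or}\qquad V=H\cap H^1\ \text{ (stress-free)}.$$
Put $P_\nu=P-i\nu Q$. For $f\in H$, equation (1) reads $\partial_tu=-iP_\nu u+fe^{-i\omega t}$. Its time-periodic solution has amplitude $u_\nu=-i(P_\nu-\omega)^{-1}f$ and dissipation rate
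$$\mathcal D_\nu(\omega,f)=\nu q(u_\nu)=\operatorname{Im}\langle(P_\nu-\omega)^{-1}f,f\rangle .$$

The main example is the shell $\eta<|x|<1$, the standard model of the fluid layer of a planet or star. The physics literature makes two predictions.

1. Rieutord, Georgeot and Valdettaro [RGV] argued that rays in the shell generically converge to attractors. They also argued that, as $\nu\to0$, the eigenfrequencies tend to a set that is not dense, in contrast with the full ball.
2. Ogilvie and Lin [OL] conjectured that, where attractors occur, $\mathcal D_\nu$ tends to a nonzero limit independent of the size and form of the damping. Ogilvie [O] derived this by formal asymptotics in a model problem. Numerical evidence for the shell is in [RV].

### 1.2. Previous results

Colin de Verdière and Saint-Raymond [CS] modelled $P$ by a pseudodifferential operator of order zero on a closed surface; see also [DZ1]. Motivated by [RGV], Galkowski and Zworski [GZ] proved that viscous eigenvalues converge to resonances for analytic models on tori. For smooth models on closed manifolds, Frantz and Wrochna [FW] proved convergence of the viscous resolvent, and an $O(\nu^{-1/3})$ bound on a negative Sobolev space.

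In domains with boundary, Dyatlov, Wang and Zworski [DWZ] proved the inviscid limiting absorption principle for planar internal waves under a Morse–Smale hypothesis. Li [L] allowed corners.

The best result with both viscosity and a boundary is due to Jézéquel and Wang [JW]. They consider real-analytic planar domains in which each family of characteristics is tangent to the boundary at exactly two points. They show that a Morse–Smale frequency has a fixed complex neighbourhood free of viscous eigenvalues. They identify the boundary layers at the tangency points as the main obstacle in the $C^\infty$ case.

These results all assume a dynamical hypothesis, and none applies to the shell. The shell is three-dimensional, and its ray map is discontinuous because rays graze the core.

### 1.3. Results

**Theorem A.** *Let Ω be the shell $\eta<|x|<1$, with any $0<\eta<1$. Fix any $m$ and either boundary condition. There is an open dense set $\mathcal N_m\subset(-1,1)$ such that for every $\omega\in\mathcal N_m$:*

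1. *For all $f\in H\cap H^1$, $\mathcal D_\nu(\omega,f)\to\pi\rho_f(\omega)$ as $\nu\to0$. Here $\rho_f$ is the density of the spectral measure of $f$ for the inviscid operator $P$. The limit is positive for all $f$ outside a closed proper subspace of $H\cap H^1$.*
2. *$\|(P_\nu-\omega)^{-1}\|\asymp\nu^{-1/3}$.*
3. *For small ν, $P_\nu$ has no eigenvalues in a complex neighbourhood of ω that is independent of ν.*

*In particular, the real limit points of eigenvalues of $P_\nu$, as $\nu\to0$, form a nowhere dense set.*

This follows from a theorem for general containers and a theorem about rays. We first define the rays.

Let $D=\{(r,x_3)\in\mathbb R^2:(r,0,x_3)\in\Omega\}$. For $|\omega|=\sin\alpha$ with $0<\alpha<\pi/2$, put
$$\ell_\pm=r\cos\alpha\pm x_3\sin\alpha .$$
A *±critical point* is a critical point of $\ell_\pm|_{\partial D}$. Suppose these are nondegenerate. Such a point is *concave* if its tangent line lies locally in $\overline D$, and *convex* otherwise. A *±chord* is the closure of a component of $D\cap\{\ell_\pm=\text{const}\}$. A convex ±critical point counts as a ±chord of length zero.

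Call $p\in\partial D$ *ordinary* if it is not a concave critical point. Then $p$ is an end of exactly one chord of each sign; let $\gamma_\pm(p)$ be the other end. Applying $\gamma_+$ and $\gamma_-$ alternately gives two *half-rays* $p=p_0,p_1,\dots$, according to which map is applied first.

A half-ray stops if it reaches a concave critical point, which it may do tangentially or transversally. If it never stops, put $k_j=|dp_j/dp_0|^{-1}$. This is the amplification of the wave number after $j$ reflections. The half-ray *focuses* if $k_j\to\infty$ or if it stops transversally.

**Definition.** The frequency ω is *focusing* if the critical points are nondegenerate, no chord of positive length is tangent to $\partial D$ at both ends, and from every ordinary point at least one half-ray focuses.

The Morse–Smale condition of [DWZ, JW] implies this.

Let $\partial_\pm$ be the coordinate vector fields of $(\ell_+,\ell_-)$. An *escape field* is a smooth real vector field $X=a\partial_++b\partial_-$ on $\overline D$, tangent to $\partial D$, such that
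$$\partial_-a>0,\qquad \partial_+b>0\qquad\text{on }\overline D .$$
Let $\mathcal N$ be the set of frequencies that admit an escape field. It is open and does not depend on $m$.

**Theorem B.** *Let Ω be any smooth axisymmetric container, with either boundary condition.*

(a) *Every focusing frequency belongs to $\mathcal N$.*

(b) *The eigenvalues of $P$ in $\mathcal N$ have finite multiplicity and do not accumulate in $\mathcal N$. Let $\mathcal N_m$ be $\mathcal N$ with these eigenvalues removed. Then $\mathcal N_m\subset\operatorname{spec}P$, and the spectrum there is purely absolutely continuous.*

*In* (c)–(e), *let $\omega\in\mathcal N_m$ and $f,g\in H\cap H^1$.*

(c) *$\langle(P_\nu-z)^{-1}f,g\rangle$ has a limit as $(z,\nu)\to(\omega,0)$ with $\nu\ge0$, $\operatorname{Im}z\ge0$ and $\nu+\operatorname{Im}z>0$. In particular $\mathcal D_\nu(\omega,f)\to\pi\rho_f(\omega)$. The $f$ with $\rho_f(\omega)=0$ form a closed proper subspace of $H\cap H^1$.*

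(d) *$\|(P_\nu-\omega)^{-1}\|\asymp\nu^{-1/3}$, and $\|u_\nu\|^2\le C\nu^{-1/3}\|f\|_{H^1}^2$.*

(e) *Let $u$ solve (1) with $u(0)=0$. As $t\to\infty$ and $\nu\to0$, in any order or jointly,*
$$\frac1t\Big(\frac12\|u(t)\|^2+\nu\int_0^tq(u(s))\,ds\Big)\longrightarrow\pi\rho_f(\omega).$$

(f) *Suppose Ω has a defining function that is real analytic near $\overline\Omega$, and let $\omega_0\in\mathcal N$. There is a fixed complex disc about $\omega_0$ in which, for small $\nu>0$, $P_\nu$ has exactly $\dim\ker(P-\omega_0)$ eigenvalues, counted with algebraic multiplicity. They converge to $\omega_0$.*

By (c), no-slip viscosity, stress-free viscosity and linear friction ($\operatorname{Im}z>0$) give the same limit. When $\rho_f(\omega)>0$, parts (c) and (d) give $\|u_\nu\|/\|\nabla u_\nu\|=O(\nu^{1/3})$, which matches the predicted width of the shear layers.

**Theorem C.** *In every spherical shell, the focusing frequencies are dense in $(-1,1)$.*

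Theorems B and C imply Theorem A. For its last assertion, note that the eigenvalues of $P_\nu$ have real part in $[-1,1]$. Section 6 treats smooth planar aquaria.

We do not prove that $\mathcal N$ has full measure in the shell, and our constants depend on $m$.

### 1.4. Method

The flow of an escape field acts on velocity fields and preserves both incompressibility and the boundary conditions. We use its generator in Mourre's commutator method [M], at the level of quadratic forms. No boundary layer has to be constructed.

Mourre theory was used for the boundaryless model in [CS], and a version for dissipative forms is in [Ro]. Deformations along vector fields appear in [GZ, Appendix B] and [JW]. The duality argument of Section 2 is in the spirit of Sullivan [Su]. Section 3 uses monotone twisting, as in Peixoto [Pe], and a reversing symmetry, as in the theory of symmetric interval exchanges [FZ].

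## 2. Focusing frequencies admit an escape field

We prove Theorem B(a). The proof applies to any bounded open $D\subset\mathbb R^2$ with smooth boundary.

Use $(x,y)=(\ell_+,\ell_-)$ as Cartesian coordinates, so that +chords are vertical and −chords are horizontal. Parametrize $\partial D$ by arclength $s$ in these coordinates, with $D$ on the left. This changes the $k_j$ only by bounded factors. The signed curvature κ is positive at convex critical points and negative at concave ones.

Suppose there is no escape field. The pairs $(a_y,b_x)$ coming from tangent fields then form a subspace of $C(\overline D)^2$ that misses the open cone of positive pairs. By Hahn–Banach there are finite measures $\mu_\pm\ge0$ on $\overline D$, not both zero, such that
$$\int a_y\,d\mu_++\int b_x\,d\mu_-=0\qquad\text{for every tangent field }(a,b). \tag{2}$$

**Structure of $\mu_\pm$.** Taking $b=0$ and $a\in C_c^\infty(D)$ gives $\partial_y\mu_+=0$ in $D$. Hence $\mu_+|_D$ is a superposition of normalized length measures on +chords Γ of positive length, with respect to a finite measure $m_+$. Thus
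$$\int_Da_y\,d\mu_+=\int\frac{a(\text{top of }\Gamma)-a(\text{bottom of }\Gamma)}{|\Gamma|}\,dm_+(\Gamma).$$
Next take $b=0$ and $a=\varrho\,\varrho_y$, where ϱ is a defining function of $D$. This gives $\int_{\partial D}\varrho_y^2\,d\mu_+=0$. So $\mu_+|_{\partial D}$ is carried by the +critical points. The same statements hold for $\mu_-$.

**Reduction to the boundary.** On $\partial D$ a tangent field equals $h\partial_s$, where $h$ is an arbitrary smooth function. So $a=hx'$ and $b=hy'$ there.

We have $x'\le0$ at the top of a vertical chord and $x'\ge0$ at its bottom. We have $y'\ge0$ at the right end of a horizontal chord and $y'\le0$ at its left end. Differentiating along $\partial D$ gives $a_y=-\kappa h$ at +critical points and $b_x=\kappa h$ at −critical points.

Therefore (2) says that $\sigma_+=\sigma_-$, where
$$\sigma_+=\int\sum_{p\in\partial\Gamma}\frac{|x'(p)|}{|\Gamma|}\,\delta_p\;dm_+(\Gamma)+\kappa\,\mu_+|_{\partial D},$$
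and $\sigma_-$ is defined in the same way with $y'$, $m_-$ and $\mu_-$. These measures are finite, because the interior ball condition bounds $|x'(p)|/|\Gamma|$ and $|y'(p)|/|\Gamma|$. Call their common value σ.

At a concave +critical point $p$,
$$\sigma_+(\{p\})=\kappa\mu_+(\{p\})\le0\le\sigma_-(\{p\}),$$
so both sides vanish. The same holds at concave −critical points. Hence $\sigma\ge0$, and σ is carried by ordinary points. Since no chord of positive length is tangent at both ends, $\sigma\ne0$.

**Transport along rays.** From $x\circ\gamma_+=x$ we get $|x'(\gamma_+p)|\,|\gamma_+'(p)|=|x'(p)|$. Also $\gamma_+'=-1$ at convex +critical points. The same holds for $\gamma_-$. It follows that
$$\sigma(\gamma_\pm E)=\int_E|\gamma_\pm'|^{-1}d\sigma \tag{3}$$
for Borel sets $E$ such that $E$ and $\gamma_\pm E$ consist of ordinary points.

A chord that ends transversally at a concave critical point is not an atom of $m_\pm$, since σ has no atom at that point. By (3), the countably many points with a half-ray that stops transversally carry no mass.

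Let $E$ be the set of points whose half-ray starting with $\gamma_+$ is infinite and has $k_j\to\infty$. By (3), $\int_Ek_j\,d\sigma\le\sigma(\partial D)$ for every $j$. Fatou's lemma gives $\sigma(E)=0$. The same holds with $\gamma_-$.

Since ω is focusing, these null sets cover all ordinary points. So $\sigma=0$, a contradiction. ∎

## 3. Rays in the shell: proof of Theorem C

### 3.1. The return map

Identify $D$ with the annulus $\eta<|\zeta|<1$ in ℂ, so that $\ell_\pm(\varrho e^{i\theta})=\varrho\cos(\theta\mp\alpha)$. A *state* is a point of the outer circle together with the sign of the next chord. Modulo the symmetries $\zeta\mapsto-\zeta$ and $\zeta\mapsto\bar\zeta$, every state is $(e^{i\theta},+)$ with $\theta\in\mathbb R/\pi\mathbb Z$. Put
$$t=2\alpha\in(0,\pi),\qquad x=\tfrac\pi2+\alpha-\theta,\qquad \beta=\arcsin\eta,\qquad g(y)=\arcsin(\eta\sin y).$$
The function $g$ maps $[-\frac\pi2,\frac\pi2]$ onto $[-\beta,\beta]$. It satisfies $0<g'\le\eta$ in the interior, and $g'(\pm\frac\pi2)=0$. Write $[y]$ for the representative of $y$ modulo π in $(-\frac\pi2,\frac\pi2)$.

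If the chord misses the core, the next state is $(e^{i(2\alpha-\theta)},-)$. If $x=g(y)$, the chord meets the core at polar angle $\frac\pi2+\alpha-y$. There $\ell_-=\eta\sin(y-t)$, and the ray returns to the outer circle along a −chord. So the return map on $\mathbb R/\pi\mathbb Z$ is
$$F_t(x)=x+t\quad(x\notin[-\beta,\beta]),\qquad F_t(g(y))=g([y-t])+t .$$

It is undefined on the set $S=\{\beta,-\beta,c\}$ of *singular points*, where $c=g(t-\frac\pi2)$. At $\pm\beta$ the ray stops tangentially, and at $c$ it stops transversally.

The map $F=F_t$ is injective and has three increasing analytic branches. Its image omits exactly the three *singular values*
$$E_\pm=t\pm\beta,\qquad N=t-c .$$
Its one-sided limits at $S$ are
$$F(\beta^+)=F(c^-)=E_+,\qquad F((-\beta)^-)=F(c^+)=E_-,\qquad F(\beta^-)=F((-\beta)^+)=N. \tag{4}$$

Let $\iota(x)=t-x$. Then $\iota F$ is an involution: it is $x\mapsto-x$ off $[-\beta,\beta]$, and $g(y)\mapsto g([t-y])$ inside. Hence $\iota F\iota=F^{-1}$. Also $\iota E_\pm=\mp\beta$ and $\iota N=c$.

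For a singular value $s$, write $s_n(t)=F_t^n(s(t))$ whenever this is defined. A *connection* $s\to e$ of length $n\ge0$ means that $s_n=e\in S$. Reversing it gives a connection $\iota e\to\iota s$.

A point is *captured* if its forward orbit is infinite and converges to a hyperbolic attracting periodic orbit. This is an open condition on $(x,t)$.

### 3.2. Dependence on the parameter

On each branch, $\partial_tF_t\ge1-\eta$. The speed $v_n=\partial_ts_n$ satisfies either $v_{n+1}=v_n+1$ or
$$v_{n+1}=1+g'([y-t])\Big(\frac{v_n}{g'(y)}-1\Big).$$
In both cases $v_n\ge0$ implies $v_{n+1}\ge\min(1,v_n+1-\eta)$. Moreover $0<c'(t)\le\eta$. So $v_0=1$ for $E_\pm$, and $v_0\ge1-\eta$ for $N$. With $n_0=\lceil1/(1-\eta)\rceil$ we obtain
$$v_n\ge1-\eta\ \text{ always},\qquad v_n\ge1\ \text{ if }s=E_\pm\text{ or }n\ge n_0. \tag{5}$$

Call a connection $N\to c$ of length less than $n_0$ *short*. Every other connection is transversal: $\partial_t(s_n-e)\ge1-\eta$.

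**Lemma 1.** *The set $Z$ of parameters with a connection or a nonhyperbolic periodic orbit is countable. The parameters without short connections contain an open dense set.*

*Proof.* We first show that no connection persists on an interval of parameters. By transversality we need only exclude $N_n(t)\equiv c(t)$.

In that case $\iota N_j=N_{n-j}$. If $n=2j$, then $2N_j=t$ modulo π. If $n=2j+1$, then $N_j$ is fixed by $\iota F$. Then either $N_j\equiv\frac\pi2$, which contradicts (5), or $N_j=g(y)$ with $2y=t$ modulo π.

So there is a function $w(t)$ with $2w-t$ constant that is obtained from $t$ by finitely many operations of two kinds:

- $w\mapsto\pm w+kt+\text{const}$, with $k\in\mathbb Z$;
- $w\mapsto\tilde w$, where $\sin\tilde w=\eta^{\pm1}\sin w$.

At each stage $e^{iw}$ is an algebraic function of $e^{it}$. So all these functions continue analytically along a suitable half-line $t=t_0+i\lambda$, $\lambda\ge0$. The second operation gives $|\operatorname{Im}\tilde w|=|\operatorname{Im}w|+O(1)$. By induction and continuity, at every stage $\operatorname{Im}w=k\lambda+O(1)$ for some integer $k$. This contradicts $\operatorname{Im}w=\lambda/2$.

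Let $W_n$ be the set of parameters where $s_n$ is defined. By analyticity, $W_{n+1}$ is obtained from $W_n$ by removing a relatively closed discrete set. So every $W_n$ is open with countable complement. This proves both statements about connections.

Finally, $\partial_tF_t^n>0$. So the set $\{F_t^n(x)=x\}$ is locally an analytic graph $t=\phi(x)$. Nonhyperbolic orbits correspond to critical points of φ, and an analytic function has only countably many critical values. ∎

We use Schwartz's theorem [Sc]: a minimal set of a $C^2$ flow on a compact connected surface is a fixed point, a closed orbit, or the whole surface.

**Lemma 2.** (i) *If $t\notin Z$ and the forward orbit of $x$ stays at positive distance from $S$, then $x$ is periodic or captured.*

(ii) *If a singular value has no connection for any $t$ in an open interval $J$, then it is captured for all $t\in J\setminus Z$.*

(iii) *If $t\notin Z$ and all three singular values are captured, then the frequency is focusing.*

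*Proof.* (i) The closure of the orbit contains a minimal set. Suspend $F$ near this closure, embed the result in a closed surface, and cut off the vector field away from the suspended set. By Schwartz's theorem the minimal set is a periodic orbit, which is hyperbolic since $t\notin Z$.

If it is attracting, $x$ is captured. If it is repelling, it has arbitrarily small neighbourhoods invariant under $F^{-1}$. The orbit of $x$ enters all of them, so $x$ lies on the periodic orbit.

(ii) For $n\ge n_0$ and $e\in S$, the function $s_n-e$ has derivative at least $1-\eta$ and never vanishes modulo π on $J$. So
$$\operatorname{dist}(s_n(t),S)\ge(1-\eta)\operatorname{dist}(t,\partial J).$$
A singular value has no preimage, so it is not periodic. Apply (i).

(iii) By (4), every point in a punctured neighbourhood of $S$ is captured. By (i), every infinite forward orbit is captured or periodic.

Consider the two half-rays from an ordinary point. They cannot both stop, since there are no connections. If an infinite one is captured, then $k_j\to\infty$ along it. Otherwise it is a repelling periodic orbit, and the opposite half-ray is an attracting one. The remaining conditions in the definition of focusing are clear for the annulus. ∎

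### 3.3. Creating an attractor

**Lemma 3.** *Every open interval $J$ without short connections contains a parameter at which some singular value is captured.*

*Proof.* Suppose not.

*Step 1: in $J$ there are no connections $N\to\pm\beta$.* By reversal, it suffices to exclude $E_\pm\to c$. Suppose $E_-\to c$ has length $n$ at the parameter $t_0$. Consider
$$\Psi_t(\xi)=F_t^{n+1}(c(t)+\xi)-c(t),\qquad 0<\xi\le\xi_0 .$$
It extends smoothly to $\xi=0$. We have $\Psi_{t_0}(0)=0$ and $\partial_t\Psi_t(0)>0$. Also $\Psi_t'(0)=0$, because $g'(-\frac\pi2)=0$.

For $\xi_0$ small and $t$ slightly larger than $t_0$, $\Psi_t$ is therefore a contraction of $[0,\xi_0]$ into $(0,\xi_0)$. Then $E_-$ is captured, contrary to assumption. For $E_+$, use the left side of $c$ and $t<t_0$.

*Step 2: choice of a parameter.* By Lemma 2(ii) and Step 1, connections $N\to c$ occur for a dense set of parameters in $J$. They are transversal. Just after such a parameter, an iterated preimage of $c$ lies slightly to the left of $N$. Just before it, one lies slightly to the right.

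By Baire's theorem we can fix $t\in J\setminus Z$ such that iterated preimages of $c$ accumulate at $N$ from both sides. Fix $\delta>0$ with $[t-\delta,t+\delta]\subset J$. Call an interval *thin* if its length is less than $(1-\eta)\delta$.

*Step 3: a sweeping argument.* We claim that there is no open interval $I$ with endpoint $N$, and no $k\ge0$, such that all of the following hold:

- $I,FI,\dots,F^{k-1}I$ avoid $S$;
- one of $I,FI,\dots,F^kI$ is thin;
- the closure of $F^kI$ contains β or $-\beta$.

Suppose there is, with $I$ to the right of $N$. If $I$ lies to the left, decrease the parameter instead of increasing it in what follows. Using lifts to ℝ, write $F^jI=(N_j(t),b_j)$.

Let $t^*\le t+\delta$ be maximal such that, for all $t'\in[t,t^*)$ and $j\le k$, the point $N_j(t')$ is defined and lies in $[N_j(t),b_j)$. By (5) and thinness, $t<t^*<t+\delta$.

Let $j<k$ and $t\le t'<t^*$. Singular points never move to the left as the parameter increases, and none has met $N_j$. So $[N_j(t'),b_j)$ stays in one branch of $F_{t'}$. If $N_j(t')\to b_j$ as $t'\to t^*$, then $\partial_tF\ge1-\eta$ gives $\lim N_{j+1}(t')>b_{j+1}$, which is impossible. So the limit of $N_j(t')$ lies in $(N_j(t),b_j)$.

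By induction on $j<k$, the point $N_j(t^*)$ is defined and nonsingular. Indeed, it is not $\pm\beta$, because these points do not move. It is not $c$: this follows from (5) if $j\ge n_0$, and from the absence of short connections if $j<n_0$.

Maximality of $t^*$ now forces $N_k(t^*)=b_k$. So $N_k(t')$ sweeps the closure of $F^kI$ as $t'$ runs over $[t,t^*]$. This produces a connection $N\to\pm\beta$, contradicting Step 1.

*Step 4: conclusion.* By Lemma 2(i), the orbit of $N$ accumulates at a singular point. Suppose it does so from the right. In the other case, exchange left with right and $E_-$ with $E_+$.

Let $I_0$ be a thin open interval with right endpoint $N$. Inductively, let $I_j'$ be the component of $I_j\setminus S$ adjacent to $N_j$, and put $I_{j+1}=F(I_j')$. Each $I_j$ is the image under $F^j$ of a thin interval adjacent to $N$ whose earlier images avoid $S$. By Step 3, no $I_j$ contains $\pm\beta$.

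Call $j$ a *cutting time* if $c\in I_j$. By Step 2 there are infinitely many cutting times. Since the orbit of $N$ approaches $S$ from the right, $\liminf|I_j'|=0$. The branches of $F$ are uniformly continuous, so $\liminf|I_j|=0$. Choose consecutive cutting times $j<k$ such that one of $I_{j+1},\dots,I_k$ is thin.

By (4), $I_{j+1}=(E_-,N_{j+1})$. With $n=k-j-1$, the map $F^n$ carries this interval continuously onto $I_k$, which contains $c$. Let $A=(E_-,x^*)$, where $F^nx^*=c$.

The interval $I=\iota F^nA$ has the endpoint $\iota c=N$, and
$$F^iI=\iota F^{n-i}A\qquad(0\le i\le n).$$
For $i<n$ these intervals avoid $S$, because the image of $F$ omits $\iota S$. One of them is thin. The last one, $\iota A$, has the endpoint $\iota E_-=\beta$. This contradicts Step 3. ∎

**Proof of Theorem C.** By Lemmas 1 and 3, every parameter interval contains an open subinterval $J$, without short connections, on which some singular value $s$ is captured. Let $s'$ be another singular value. We show that $s'$ is captured somewhere in $J$, and hence on a subinterval.

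If $s'$ has no connection in $J$, use Lemma 2(ii). Otherwise $s'\to e$ at some $t_0\in J$. Here $e\ne\iota s$, since otherwise reversal would give a connection starting at $s$. By (4), $s$ is then one of the two one-sided limits of $F$ at $e$. By transversality, a small change of $t$ moves the orbit of $s'$ to that side of $e$. The next iterate is close to $s(t_0)$, so it is captured.

Repeat this for the third singular value. We obtain an interval on which all three are captured, and Lemma 2(iii) finishes the proof. ∎

## 4. An abstract vanishing viscosity theorem

Let $V\subset H$ be Hilbert spaces, with dense compact inclusion. Let $P$ be bounded and self-adjoint on $H$. Let $q(u)=\langle Qu,u\rangle$ be a nonnegative form on $V$, with $\|u\|_V^2=\|u\|^2+q(u)$.

For $0<\nu\le1$, let $V_\nu$ be $V$ with the norm $\|u\|_\nu^2=\|u\|^2+\nu q(u)$, and let $V_0=H$. The norm of the antidual $V_\nu^*$ is $\|w\|_*=\|(1+\nu Q)^{-1/2}w\|$. Put
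$$T=T(z,\nu)=P-z-i\nu Q:\ V_\nu\to V_\nu^* .$$
By Lax–Milgram, $T$ is invertible for $\operatorname{Im}z>0$. For $\nu>0$ it is therefore Fredholm of index zero for all $z$. All constants below are independent of ν.

Fix $\omega_0\in\mathbb R$ and assume the following.

**(H1)** $U_t$ is a strongly continuous group on $H$ and on $V$. Its generator $L$ on $H$ is bounded from $V$ to $H$. Write $A_t=U_t^*AU_t$, and let primes denote $t$-derivatives at $0$. The families $I_t,P_t\in\mathcal L(H)$ and $Q_t\in\mathcal L(V,V^*)$ are smooth in norm, where $I$ is the identity.

**(H2)** There are $c,C>0$ and a compact operator $K$ from $H$ to a Hilbert space such that, for $0\le\nu\le1$ and $u\in V_\nu$,
$$c\|u\|^2\le\langle(P-\omega_0)'u,u\rangle+C\big(\nu q(u)+\|(P-\omega_0)u\|_*^2+\|Ku\|^2\big).$$

**(H3)** For all large $k$ there are unit vectors $w_k\in D(Q)$ with $\|(P-\omega_0)w_k\|\le C/k$ and $\|Qw_k\|\le Ck^2$.

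The group need not be unitary, so $(P-\omega)'=P'-\omega I'$. We give $D(L^*)$ its graph norm, and put $\Delta=\{|z-\omega_0|\le\delta,\ \operatorname{Im}z\ge0\}$ for a small $\delta>0$.

**Proposition 4.** (i) *Near $\omega_0$, $P$ has finitely many eigenvalues, counted with multiplicity.*

*In* (ii)–(iv), *assume that $\omega_0$ is not an eigenvalue.*

(ii) *For $f,g\in D(L^*)$, the function $\langle T(z,\nu)^{-1}f,g\rangle$ extends continuously to $z\in\Delta$ and is bounded by $C\|f\|_{D(L^*)}\|g\|_{D(L^*)}$. As $\nu\to0$ it converges, uniformly on Δ, to its value at $\nu=0$.*

(iii) *For small $\nu>0$, $T(z,\nu)$ is invertible on Δ. Moreover*
$$\|T(\omega_0,\nu)^{-1}\|_{H\to H}\asymp\nu^{-1/3},\qquad \|T(\omega_0,\nu)^{-1}f\|^2\le C\nu^{-1/3}\|f\|_{D(L^*)}^2 .$$

(iv) *$\operatorname{Im}\langle(P-\omega_0-i0)^{-1}f,f\rangle>0$ for some $f\in D(L^*)$.*

(v) *If $I_t,P_t,Q_t$ extend holomorphically to complex $t$ near $0$, the conclusion of Theorem B(f) holds.*

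### 4.1. A regularized inverse

Approximating $CK^*K$ by an operator $\Pi\ge0$ of finite rank, we get from (H2)
$$c\|u\|^2\le\langle((P-\omega_0)'+\Pi)u,u\rangle+C\big(\nu q(u)+\|(P-\omega_0)u\|_*^2\big). \tag{6}$$

If $\omega_0$ is not an eigenvalue, we can and do take $\Pi=0$. Indeed, $P-\omega_0:H\to V^*$ is then injective. By weak compactness, for every $\varepsilon>0$,
$$\|Ku\|\le\varepsilon\|u\|+C_\varepsilon\|(P-\omega_0)u\|_{V^*},$$
and $\|\cdot\|_{V^*}\le\|\cdot\|_*$.

Since $\nu\|u\|_V^2\le\|u\|_\nu^2$, the operators $T,T',T''$ are uniformly bounded from $V_\nu$ to $V_\nu^*$.

**Lemma 5.** *Let $\delta,\epsilon_0$ be small. For $z\in\Delta$ and $0<\epsilon\le\epsilon_0$, put $\mathcal T=T-i\epsilon(T'+\Pi)$. Then*
$$c\epsilon\|u\|_\nu^2\le-\operatorname{Im}\langle\mathcal Tu,u\rangle+C\epsilon\min(\|\mathcal Tu\|_*,\|\mathcal T^*u\|_*)^2. \tag{7}$$
*In particular $\mathcal T:V_\nu\to V_\nu^*$ is invertible, and $\|\mathcal T^{-1}\|\le C/\epsilon$.*

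*Proof.* The forms $P',I',Q'$ are Hermitian, so
$$-\operatorname{Im}\langle\mathcal Tu,u\rangle=\operatorname{Im}z\,\|u\|^2+\nu q(u)+\epsilon\langle((P-\operatorname{Re}z)'+\Pi)u,u\rangle .$$
Also
$$\|(P-\omega_0)u\|_*\le\|\mathcal Tu\|_*+(\nu q(u))^{1/2}+C(\delta+\epsilon)\|u\|_\nu,$$
and the same holds with $\mathcal T^*$. Insert (6). The error $C\epsilon\nu q(u)$ is absorbed by $\nu q(u)$, and the other errors are absorbed for small δ and ε. This proves (7). It follows that $\mathcal T$ and $\mathcal T^*$ are both bounded below by $\epsilon/C$. ∎

### 4.2. Proof of (ii)

Here $\Pi=0$. Let $\mathcal G=\mathcal T^{-1}$ and $\Phi(\epsilon)=\langle\mathcal Gf,f\rangle$. Fix any $\tau\in\mathbb R$, and normalize $f$ by
$$\|f\|+\|(L^*+i\tau)f\|=1 .$$
No constant will depend on τ. This freedom is used in §4.4.

Apply (7) to $\mathcal Gf$ and $\mathcal G^*f$. For a large constant $C_1$, the function $\psi(\epsilon)=\operatorname{Im}\Phi(\epsilon)+C_1\epsilon$ satisfies
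$$\epsilon\big(1+\|\mathcal Gf\|_\nu^2+\|\mathcal G^*f\|_\nu^2\big)\le C\psi(\epsilon). \tag{8}$$

Differentiate the identity $\langle(U_t^*\mathcal TU_t)^{-1}f,f\rangle=\langle\mathcal GU_{-t}^*f,U_{-t}^*f\rangle$ at $t=0$. This gives
$$\langle\mathcal G(T'-i\epsilon T'')\mathcal Gf,f\rangle=\langle\mathcal G(L^*+i\tau)f,f\rangle+\langle\mathcal Gf,(L^*+i\tau)f\rangle,$$
where the two terms containing τ cancel. Since $\partial_\epsilon\Phi=i\langle\mathcal GT'\mathcal Gf,f\rangle$, estimate (8) yields
$$|\partial_\epsilon\Phi|\le C(\psi/\epsilon)^{1/2}+C\psi,\qquad |\partial_\epsilon\sqrt\psi|\le C\epsilon^{-1/2}+C\sqrt\psi . \tag{9}$$

We have $|\Phi(\epsilon_0)|\le C$. Gronwall's inequality gives $\psi\le C$ on $(0,\epsilon_0]$. So $\Phi(0+)$ exists, is bounded, and satisfies $|\Phi(\epsilon)-\Phi(0+)|\le C\epsilon^{1/2}$. It equals $\langle T^{-1}f,f\rangle$ whenever $T$ is invertible.

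By (8), $|\partial_z\Phi(\epsilon)|\le C/\epsilon$. Choosing ε comparable to $|z-z'|^{2/3}$ shows that $\Phi(0+)$ is Hölder continuous of exponent $1/3$ in $z\in\Delta$, uniformly in ν.

For fixed $z$ with $\operatorname{Im}z>0$, the vectors $u=T(z,\nu)^{-1}f$ have $\|u\|_\nu$ bounded. So $\nu Qu=O(\sqrt\nu)$ in $V^*$. Every weak limit in $H$ as $\nu\to0$ therefore equals $(P-z)^{-1}f$. Equicontinuity upgrades this to uniform convergence on Δ. Polarization completes the proof.

### 4.3. Proof of (i) and (iii)

For real ω and $B=P-\omega$, we have the identity
$$\langle(B_t-B)U_{-t}u,u\rangle=\langle Bu,U_tu\rangle-\langle U_{-t}u,Bu\rangle. \tag{10}$$

If $Bu=0$, divide by $t$ and let $t\to0$. This gives $\langle B'u,u\rangle=0$. By (6), a unit eigenvector with eigenvalue near $\omega_0$ satisfies $\langle\Pi u,u\rangle\ge c/2$. An orthonormal family of such vectors has at most $2c^{-1}\operatorname{tr}\Pi$ members. This proves (i).

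Now let $\Pi=0$ and $\nu>0$. Let $\omega\in\Delta$ be real, and suppose $T(\omega,\nu)u=f\in H$. Put
$$\Sigma=\sup_{|s|\le1}|\langle f,U_su\rangle| .$$
Taking imaginary parts gives $\nu q(u)\le\Sigma$, so $\nu\|u\|_V^2\le\Sigma+\nu\|u\|^2$.

For $0<t\le1$, the left side of (10) is $t\langle B'u,u\rangle+O(t^2\|u\|\|u\|_V)$. Since $Bu=f+i\nu Qu$, the right side is $O(\Sigma+\nu\|u\|_V^2)$. Take $t=\nu^{1/3}$, and put $Y=\nu^{-1/3}\Sigma+\nu^{2/3}\|u\|^2$. Then
$$\langle B'u,u\rangle\le CY+C\|u\|\,Y^{1/2}.$$
Insert this in (6). For small ν and δ we obtain
$$\|u\|^2\le C\big(\nu^{-1/3}\Sigma+\|f\|^2\big). \tag{11}$$

Since $\Sigma\le C\|f\|\|u\|$, this gives $\|u\|\le C\nu^{-1/3}\|f\|$. So $T$ is injective, hence invertible, and the upper bound holds. The lower bound follows from (H3) with $k=\nu^{-1/3}$.

For $f\in D(L^*)$, part (ii) with $g=U_s^*f$ gives $\Sigma\le C\|f\|_{D(L^*)}^2$. Then (11) gives the last assertion of (iii).

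### 4.4. Proof of (iv)

Suppose the imaginary part vanishes for all $f\in D(L^*)$. Take $\nu=0$ and $z=\omega_0$ in §4.2, and let $B=P-\omega_0$. Then $\psi(0+)=0$, so (9) gives $\psi\le C\epsilon$. By (8), $\mathcal Gf$ is bounded as $\epsilon\to0$, and a weak limit $u$ solves $Bu=f$. Hence, uniformly in τ,
$$|\langle g,f\rangle|\le C\big(\|f\|+\|(L^*+i\tau)f\|\big)\|Bg\|\qquad(g\in H).$$

For a fixed large Λ, put
$$\mathcal R_\tau=(\Lambda+i\tau-L)^{-1}=\int_0^\infty e^{-(\Lambda+i\tau)t}U_t\,dt .$$
Taking $f=\mathcal R_\tau^*h$ with $h\in H$ arbitrary gives $\|\mathcal R_\tau g\|\le C\|Bg\|$. By Plancherel's theorem, $\int\|\mathcal R_\tau g\|^2d\tau\asymp\|g\|^2$.

For $g\in V$, split this integral at $|\tau|=R$. On $|\tau|>R$, use
$$i\tau\mathcal R_\tau g=g+\mathcal R_\tau(L-\Lambda)g$$
and Plancherel's theorem again. The result is
$$\|g\|^2\le C\big(R\|Bg\|^2+R^{-1}\|g\|^2+R^{-2}\|g\|_V^2\big).$$
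Take $g=w_k$, for which $\|w_k\|_V\le Ck$, and take $R=k^{3/2}$. The right side tends to zero, a contradiction.

### 4.5. Proof of (v)

We use the Gohberg–Sigal theory [DZ2, §C.4]. Let $A(z)$ be a holomorphic Fredholm family on a connected open set, invertible at some point. Then $A^{-1}$ is meromorphic. The multiplicity of a point is $\frac1{2\pi i}\operatorname{tr}\oint A^{-1}\partial_zA\,dz$, integrated over a small circle. It is unchanged by invertible holomorphic factors. It equals:

- the algebraic multiplicity, if $A=P-i\nu Q-z$;
- the order of the zero of $\det A$, if $A-1$ has finite rank;
- the rank of the residue of $A^{-1}$, if the pole is simple.

Let $T_\theta=P_\theta-zI_\theta-i\nu Q_\theta$ for small complex θ. The independence of θ below is the argument of Aguilar and Combes [AC].

*For $\nu>0$, the multiplicities of $T_\theta$ do not depend on θ.* By Lax–Milgram, $T_\theta$ is invertible at $z=iR$ for large $R$, provided $|\theta|<\theta_0$, where $\theta_0$ is independent of ν. Changing $z$ is a compact perturbation.

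For small real $s$ we have $T_{\theta+s}=U_s^*T_\theta U_s$. Over any circle on which $T_\theta$ is invertible, the power sums $\operatorname{tr}\oint z^jT_\theta^{-1}\partial_zT_\theta\,dz$ are locally holomorphic in θ and invariant under real translations. So they are locally constant, which proves the claim.

*Convergence of determinants.* Fix $\theta=-i\epsilon$ with ε small. Then
$$\widetilde T:=T_\theta-i\epsilon\Pi=\mathcal T+O(\epsilon^2)\qquad\text{as maps }V_\nu\to V_\nu^*.$$
By Lemma 5 and a Neumann series, $\widetilde T$ is invertible, uniformly in $0\le\nu\le1$, on the set
$$\mathcal O=\{|z-\omega_0|<\delta,\ \operatorname{Im}z>-c_1\epsilon\},$$
for some $c_1>0$. The multiplicities of $T_\theta$ in $\mathcal O$ are thus the orders of the zeros of
$$d_\nu(z)=\det\big(1+i\epsilon\,\Pi^{1/2}\widetilde T(z,\nu)^{-1}\Pi^{1/2}\big).$$
As at the end of §4.2, $\widetilde T(z,\nu)^{-1}\to\widetilde T(z,0)^{-1}$ weakly on $H$. The functions $d_\nu$ are uniformly bounded, so $d_\nu\to d_0$ locally uniformly.

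*The zero of $d_0$ at $\omega_0$.* The operator $T_\theta(z,0)$ is invertible for $z\in\mathcal O$ with $\operatorname{Im}z>C\epsilon$. This set is nonempty for small ε, so $d_0\not\equiv0$.

Let $\mathcal A$ be the space of $f$ for which $f_t=U_t^*f$ extends to an entire function of $t$. It is dense, by Gaussian averaging in $t$, and $f\mapsto f_\theta$ is a bijection of $\mathcal A$. For $f,g\in\mathcal A$,
$$\langle(P-z)^{-1}f,g\rangle=\langle T_\theta(z,0)^{-1}f_\theta,g_{\bar\theta}\rangle .$$
This is clear for real θ. It extends to $\theta=-i\epsilon$ when $\operatorname{Im}z>C\epsilon$, and then meromorphically to $\mathcal O\cap\{\operatorname{Im}z>0\}$.

By the spectral theorem, $(\omega_0-z)(P-z)^{-1}$ tends strongly to the projection onto $\ker(P-\omega_0)$ as $z\to\omega_0$ vertically. So $T_\theta(z,0)^{-1}$ has at most a simple pole at $\omega_0$, with residue of rank $\dim\ker(P-\omega_0)$. This number is the order of the zero of $d_0$ there. Hurwitz's theorem finishes the proof. ∎

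## 5. Rotating containers: proof of Theorem B(b)–(f)

Fix $\omega=\omega_0\in\mathcal N$. We verify (H1)–(H3). By Korn's inequality, $\|\cdot\|_V$ is equivalent to the $H^1$ norm. We also use that $\mathbb P$ is bounded on $H^1$.

### 5.1. The group

Take an escape field on $\overline D$. In case (f), write it as $\phi\nabla^\perp\varrho+\varrho Y$, where ϱ is the analytic defining function. Approximating φ and $Y$ in $C^1$ by polynomials gives an analytic escape field.

The reflection $r\mapsto-r$ sends $(\ell_+,\ell_-)$ to $(-\ell_-,-\ell_+)$, so it maps escape fields to escape fields. After averaging, the field is invariant under this reflection. Rotating it about the axis then gives a smooth axisymmetric field on $\overline\Omega$. This field is tangent to $\partial\Omega$, has no azimuthal component, and is analytic in case (f). Let $X$ be this field multiplied by $-\operatorname{sgn}\omega$.

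Let $\varphi_t$ be the flow of $X$, and put
$$U_tu=(\det D\varphi_t)\,(D\varphi_t)^{-1}\,u\circ\varphi_t .$$
Then $\langle U_tu,\nabla(p\circ\varphi_t)\rangle=\langle u,\nabla p\rangle$, and $U_t$ commutes with rotations. So $U_t$ preserves $H$. It also preserves $H^1$ and $H^1_0$, hence both choices of $V$. Its generator is a first-order differential operator with principal part $X\cdot\nabla$.

For a constant matrix $B$, the change of variables $y=\varphi_t(x)$ gives
$$\int BU_tu\cdot\overline{U_tv}\,dx=\int(\det E_t)^{-1}E_t^TBE_t\,u\cdot\bar v\,dy,\qquad E_t=D\varphi_{-t}(y). \tag{12}$$
In the same way, $q(U_tu)$ is the integral of a quadratic expression in $(u,\nabla u)$. In both cases the coefficients are smooth in $(t,y)$. When $X$ is analytic they are holomorphic in $t$ near $0$, uniformly in $y$. This proves (H1), and the hypothesis of Proposition 4(v) in case (f).

The adjoint group is $U_t^*f=\mathbb P(E_t^T\,f\circ\varphi_{-t})$. So $H\cap H^1$ embeds continuously in $D(L^*)$. It is dense in $H$ and invariant under $U_t^*$, so it is a core for $L^*$.

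### 5.2. The inviscid commutator estimate

Let $Ju=e_3\times u$, and let $B$ be the Hermitian matrix $-iJ-\omega$. Its inverse is
$$G=G_0-\frac{i}{1-\omega^2}J,\qquad G_0=\operatorname{diag}\Big(\frac{\omega}{1-\omega^2},\frac{\omega}{1-\omega^2},-\frac1\omega\Big).$$
For $u\in H$, write
$$Bu=w+\nabla p,\qquad w=(P-\omega)u,\qquad \int_\Omega p=0 .$$
Then $\partial_\vartheta p=imp$ and $\|p\|_{H^1}\le C\|u\|$. So $K:u\mapsto p\in L^2$ is compact.

**Lemma 6.** $\ c\|u\|^2\le\langle(P-\omega)'u,u\rangle+C\|w\|^2+C\|p\|^2$.

*Proof.* Write $\approx$ for equality up to $O(\|u\|(\|w\|+\|p\|))$. By (12), $(P-\omega)'$ is the form given by the matrix
$$(\operatorname{div}X)B-DX^TB-B\,DX .$$
Substituting $u=G\nabla p+Gw$ gives
$$\langle(P-\omega)'u,u\rangle\approx\int\big((\operatorname{div}X)G-G\,DX^T-DX\,G\big)\nabla p\cdot\nabla\bar p .$$

For any smooth real function φ, $u$ is orthogonal to $\nabla(\phi p)$. Hence
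$$\int\phi\,G\nabla p\cdot\nabla\bar p\approx\int\phi\,u\cdot\nabla\bar p\approx0 .$$
We add this term with $\phi=-X_r/r$, which is smooth. This replaces $\operatorname{div}X$ by the planar divergence $d=\partial_rX_r+\partial_3X_3$.

For a real matrix $A$ and a vector ξ,
$$\big((\operatorname{tr}A)J-AJ-JA^T\big)\xi=(A^Te_3)\times\xi .$$
Therefore
$$\langle(P-\omega)'u,u\rangle\approx\int\mathcal S\nabla p\cdot\nabla\bar p-\frac{i}{1-\omega^2}\int W\cdot(\nabla p\times\nabla\bar p), \tag{13}$$
where
$$\mathcal S=d\,G_0-G_0DX^T-DX\,G_0,\qquad W=\nabla X_3+\phi e_3 .$$

*The last term of (13).* For smooth $p$, integration by parts gives
$$\int_\Omega W\cdot(\nabla p\times\nabla\bar p)=\int_\Omega p\,\nabla\bar p\cdot\operatorname{curl}W+\int_{\partial\Omega}p\,\nabla\bar p\cdot(W\times n).$$
Both $W$ and the normal $n$ are smooth, axisymmetric and meridional. So $W\times n$ is azimuthal and $O(r)$; that is, it is a bounded multiple of $\partial_\vartheta$. By the trace inequality, the boundary term is at most
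$$C|m|\,\|p\|_{L^2(\partial\Omega)}^2\le C|m|\,\|p\|\,\|p\|_{H^1}.$$
By density the resulting bound holds for $p\in H^1$. So the last term of (13) is $\approx0$.

*The first term of (13).* We have $G_0(d\ell_\pm,d\ell_\pm)=0$ and $G_0(d\ell_+,d\ell_-)=2\omega$. For a meridional covector $\xi=\xi_+d\ell_++\xi_-d\ell_-$, this gives $G_0\xi=2\omega(\xi_-\partial_++\xi_+\partial_-)$. Writing $X=a\partial_++b\partial_-$, we find
$$\mathcal S\xi\cdot\xi=-4\omega\big(\partial_-a\;\xi_+^2+\partial_+b\;\xi_-^2\big)\ge c|\xi|^2,$$
by our choice of sign for $X$.

On the axis every covector is meridional. So $\mathcal S$ is positive definite on and near the axis. Away from the axis, the azimuthal component of $\nabla p$ is $imp/r=O(|p|)$. Hence, everywhere in Ω,
$$\mathcal S\nabla p\cdot\nabla\bar p\ge c|\nabla p|^2-C|p|^2 .$$
Since $\|u\|\le C(\|\nabla p\|+\|w\|)$, the lemma follows. ∎

### 5.3. The boundary layer

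To obtain (H2) we must replace $\|w\|$ by the weaker norm $\|w\|_*$. The difficulty is that $w$ does not satisfy the no-slip condition.

We use the theorem of Fujita and Morimoto [FM]: for the no-slip Stokes operator and $0<s<1$,
$$D(Q^s)=H\cap D((-\Delta_{\rm Dir})^s).$$
For $s=1/8$ this space is $H\cap H^{1/4}$, which does not involve the no-slip condition. So
$$\|Q^{1/8}w\|\le C\|w\|^{3/4}\|w\|_{H^1}^{1/4}\qquad(w\in H\cap H^1).$$
In the stress-free case the same bound follows from $D(Q^{1/2})=H\cap H^1$.

For $u\in V$ we have $\|w\|\le C\|u\|$ and $\|w\|_{H^1}\le C\|u\|_V$. Hence $\|(\nu Q)^{1/8}w\|\le C\|u\|_\nu$. Splitting the spectrum of $\nu Q$ at a number $R$ gives
$$\|w\|^2\le(1+R)\|w\|_*^2+CR^{-1/4}\|u\|_\nu^2 .$$
For a fixed large $R$, this and Lemma 6 prove (H2).

### 5.4. Quasimodes

Let $\mathbf n=\cos\alpha\,e_r+\sin\alpha\,e_3$. Choose $v\ne0$, with constant components in the cylindrical frame, such that $i\mathbf n\times v=-(\operatorname{sgn}\omega)v$. The component of $Bv$ orthogonal to $\mathbf n$ is $-i\sin\alpha\,(\mathbf n\times v)-\omega v=0$. So $Bv$ is parallel to $\mathbf n$.

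For $0\ne\chi\in C_c^\infty(D\cap\{r>0\})$, put
$$w_k=k^{-1}\operatorname{curl}\big(\chi e^{ik\ell_++im\vartheta}v\big).$$
Then $\|w_k\|\asymp1$ and $\|Qw_k\|\le Ck^2$. Also $Bw_k$ is a gradient plus $O(1/k)$. After normalization this is (H3). It also shows that $\omega\in\operatorname{spec}P$.

### 5.5. Conclusion

Proposition 4 now applies at every point of $\mathcal N$. Its parts (i) and (ii), with Stone's formula, give Theorem B(b) and the convergence in (c), with
$$\pi\rho_f(\omega)=\operatorname{Im}\langle(P-\omega-i0)^{-1}f,f\rangle .$$
This is a continuous nonnegative quadratic form on $D(L^*)$. It is nonzero by (iv), so it is nonzero on the core $H\cap H^1$. Its null space there is a closed proper subspace. Parts (iii) and (v) give (d) and (f).

For (e), Herglotz's theorem gives a positive measure $\mu_\nu$ of mass $\|f\|^2$ with
$$\langle(P_\nu-z)^{-1}f,f\rangle=\int\frac{d\mu_\nu(\lambda)}{\lambda-z}.$$
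By uniqueness of the Laplace transform, $\langle e^{-isP_\nu}f,f\rangle=\int e^{-is\lambda}d\mu_\nu$ for $s\ge0$. By the energy identity and Duhamel's formula, the quantity in (e) equals
$$\int\frac{1-\cos t(\lambda-\omega)}{t(\lambda-\omega)^2}\,d\mu_\nu(\lambda).$$
This Fejér kernel has integral π and tends to zero uniformly away from ω. Near ω, the measure $\mu_\nu$ has a density that converges uniformly to the continuous function $\rho_f$, by Proposition 4(ii). This proves (e). ∎

## 6. Smooth planar aquaria

Let $D\subset\mathbb R^2$ be a bounded domain with $C^\infty$ boundary. It need not be convex or simply connected. Viscous internal waves in $D$ are governed, as in [JW], by
$$P_{\lambda,\nu}=\partial_2^2-\lambda^2\Delta+i\lambda\nu\Delta^2\qquad\text{on }H_0^2(D).$$
Define focusing as before, with $(x_1,x_2)$ in place of $(r,x_3)$.

**Theorem D.** *Let $\lambda\in(0,1)$ be focusing, for instance Morse–Smale. Then for small $\nu>0$, $P_{\lambda,\nu}$ is invertible, and*
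$$\|P_{\lambda,\nu}^{-1}\|_{L^2\to L^2}\le C,\qquad\|P_{\lambda,\nu}^{-1}\|_{H^{-1}\to H_0^1}\asymp\nu^{-1/3}.$$
*For $f\in L^2$, the solutions $u_\nu=P_{\lambda,\nu}^{-1}f$ converge weakly in $L^2$ to the inviscid outgoing Dirichlet solution $P_{\lambda+i0,0}^{-1}f$. The dissipation $\nu\|\Delta u_\nu\|_{L^2}^2$ converges, and its limit is positive for all $f$ outside a closed proper subspace of $L^2$.*

*Proof.* Take $H=H_0^1(D)$ with the Dirichlet inner product, $V=H^2_0(D)$, and
$$\langle Pu,v\rangle=\int\partial_2u\,\partial_2\bar v,\qquad q(u)=\int|\Delta u|^2 .$$
As forms, $P_{\lambda,\nu}=-T(\lambda^2,\lambda\nu)$.

Let $a\partial_++b\partial_-$ be the escape field given by Section 2, with flow $\varphi_t$. Put $U_tu=u\circ\varphi_{-t}$. A change of variables gives (H1), and also
$$\langle(P-\lambda^2)'u,u\rangle=4\lambda^2(1-\lambda^2)\int_D\big(\partial_-a\,|\partial_+u|^2+\partial_+b\,|\partial_-u|^2\big)\ge c\|u\|_H^2 .$$
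So (H2) holds at $\omega_0=\lambda^2$ with no remainder. By (10), $\lambda^2$ is not an eigenvalue of $P$. The functions $k^{-1}\chi e^{ik\ell_+}$ with $\chi\in C_c^\infty(D)$, once normalized, give (H3).

Under the identification $H\simeq H^{-1}(D)$, the space $L^2(D)$ embeds continuously in $D(L^*)$. It is dense and invariant under $U_t^*$, so it is a core. Proposition 4(ii)–(iv) now gives all the assertions. ∎
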